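\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\bx}{\mathbf x}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pb}{\smallskip\noindent$\bullet$~}
\newenvironment{proof}{\noindent{\slshape Proof}. --- }{\hfill$\square$\medskip}
\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0mm}{\baselineskip}{-0.5em}{\normalfont\bfseries}}
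\makeatother
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{fact}[theo]{Fact}

\title{{\sc A bilinear estimate for the polynomials $x^2+y^{2m}$}\\
{\normalsize\bf and a positive proportion of friable values}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\footnotesize
{\bfseries Summary. ---} For every $m\geq1$ and every $\varepsilon>0$, the
integer $x^2+y^{2m}$ has no prime factor above $X^\varepsilon$ for a positive
proportion of the pairs $x\leq X$, $y\leq X^{1/m}$. The proof rests on a
bilinear estimate, valid in a range of polynomial width, which comes from a
comparison with random submatrices.
\end{quote}

\section*{Introduction}

This paper deals with the friable values of the polynomials $x^2+y^{2m}$.
Writing $P^+(n)$ for the largest prime factor of $n$, we prove that for all
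$m\geq1$, all $\varepsilon>0$ and all large $X$:
\begin{equation}\label{main}
\#\left\{1\leq x\leq X,\ 1\leq y\leq X^{1/m}\ :\
P^+(x^2+y^{2m})\leq X^{\varepsilon}\right\}\gg_{m,\varepsilon}X^{1+1/m}.
\end{equation}
Every polynomial is expected to have a positive proportion of such values, with
a density given by Dickman's function (see Martin~\cite{Martin} for one
variable). For polynomials with a thin set of values this is rarely known.
Binary forms were studied in~\cite{BBDT}, and Lachand~\cite{Lachand} settled the
irreducible cubic ones. For a quadratic polynomial in one variable there are
infinitely many friable values for every $\varepsilon$ (see~\cite{BFMW}), but the
known results of positive density, such as Dartyge's~\cite{Dartyge}, need a large
exponent.

The difficulty is the lack of bilinear (``Type~II'') information. Our polynomial
takes about $N^{1/2+1/2m}$ values up to $N$. Friedlander and
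Iwaniec~\cite{FI} obtained bilinear estimates for $m=2$. Merikoski~\cite{Mer}
treats $a^2+b^2$ with $b$ in a set of $N^{2/5+\varepsilon}$ integers, and
Grimmelt, Merikoski, Pandey and Pascadi~\cite{GMPP} treat $n^2+h$ on average over
$N^{1/3+\varepsilon}$ values of $h$. Here the second variable takes only
$N^{1/2m}$ values, with $m$ arbitrary. To our knowledge, no case $m\geq3$
of~(\ref{main}) is in the literature.

We start as in~\cite{FI}: we factor in $\ZZ[i]$ and apply Cauchy's inequality,
which leaves a congruence modulo a determinant. As in~\cite{Mer}, we take out a
common factor of the imaginary parts and sort Dirichlet characters by their
conductor. The congruence has too few solutions for the large sieve to apply
directly. We therefore exchange one prime factor between the two variables. In each lattice
of a certain family, the bilinear form then becomes a submatrix of one fixed
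matrix, to which the large sieve does apply. Equidistribution of Hecke points
shows that this submatrix has the moments of a random one.

Bounding an operator defined by divisibility conditions through high traces is an
idea of Helfgott and Radziwi\l\l~\cite{HR}. Determinant equations with auxiliary
prime factors are central to recent work on shifted primes and on Chowla's
conjecture~\cite{OpenAI,JLL,Lichtman}. Our auxiliary primes are powers of $X$,
and this is what gives a positive proportion with no logarithmic loss.

The first section fixes the parameters and collects the tools. The second proves
the bilinear estimate, and the third treats the main term with a sieve. In the
last section we deduce~(\ref{main}), with a prescribed parity of the number of
prime factors. We also count the values having exactly $r$ prime factors, for
$r\geq4$.

We obtain lower bounds only. The method gives neither the conjectured density
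in~(\ref{main}) nor prime values.

\section{General framework}

We identify $\ZZ[i]$ with $\ZZ^2$ and write $N(u)=|u|^2$ and
$[w,u]=\operatorname{Im}(\bar wu)=\det(w,u)$. If $[w,u]=y^m$ and
$x=\operatorname{Re}(\bar wu)$, then:
\begin{equation}\label{norm}
\bar wu=x+iy^m,\qquad x^2+y^{2m}=N(w)N(u).
\end{equation}
An element or an ideal is \emph{primitive} if no rational prime divides it. If
$u,u'$ are primitive and $k$ divides $[u,u']$, there is a unique
$a(u,u')\in(\ZZ/k\ZZ)^*$ such that $u'\equiv a(u,u')u \pmod k$.

Two elementary remarks will be used without comment. A centered ellipse of area
$A$ contains $O(1+A)$ primitive vectors. For any norm on the plane, any primitive
$u$ and any $k$, there are $O(1)$ vectors $u'$ with $[u,u']=k$ and
$\|u'\|\ll\|u\|$, since they differ by multiples of $u$.

We put $\psi_{n,t}(u)=(u/|u|)^n|u|^{it}$, and we rely on the following known
results.

\pb {\sl The large sieve.} For arbitrary coefficients, the star denoting
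primitive characters:
$$
\sum_{c\leq C}\ \sideset{}{^*}\sum_{\chi\bmod c}\Big|\sum_{n\leq Y}a_n\chi(n)\Big|^2
\ll (Y+C^2)\sum|a_n|^2 .
$$
The same holds in $\ZZ[i]$, with moduli of norm at most $C$ and elements of norm
at most $Y$ (see~\cite{Huxley}).

\pb {\sl The Siegel--Walfisz theorem in $\ZZ[i]$} (see~\cite{Mitsui}). Let $\chi$
be a primitive residue character of $\ZZ[i]$. Suppose that the norm of its
conductor, $|n|$ and $|t|$ are at most $(\log Q)^B$, and that
$(\chi,n)\neq(1,0)$. Then the sum of $\chi\psi_{n,t}$ over the elements whose
norm is a prime in $(Q,2Q]$ is $O_{A,B}(Q(\log Q)^{-A})$ for every $A$.

\pb {\sl The fundamental lemma} (see~\cite{Opera}, Chapter~6). There is an
absolute constant $C$ with the following property. For every $Y\geq2$ there are
weights $|\nu_e|\leq1$, supported on squarefree $e\leq Y^C$ with $P^+(e)\leq Y$,
such that $\sum_{e|n}\nu_e$ is at most the indicator function of the integers
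with no prime factor $\leq Y$. Moreover
$\sum_e\nu_e\varrho(e)\geq\frac12\prod_{p\leq Y}(1-\varrho(p))$ for every
multiplicative $\varrho$ with $0\leq\varrho(p)\leq\min(1/2,2/p)$.

\pb {\sl Hecke operators} (see~\cite{COU,Kim}). Let $(b,q)=1$. The $b$-th Hecke
operator, written as an unnormalized sum over cosets, has norm
$O(b^{3/4+o(1)})$ on the functions of mean zero in
$L^2(\Gamma(q)\backslash\SL_2(\RR))$, uniformly in $q$.

\pb {\sl The matrix Rosenthal inequality} (\cite{CGT}, Theorem~A.1). If the $Y_j$
are independent positive semidefinite matrices of size $n\geq3$ and $\ell\geq1$,
then, for the operator norm:
\begin{equation}\label{rosenthal}
\Big(\EE\Big\|\sum Y_j\Big\|^\ell\Big)^{1/\ell}\ll
\Big\|\sum\EE Y_j\Big\|+(\ell+\log n)\big(\EE\max_j\|Y_j\|^\ell\big)^{1/\ell}.
\end{equation}

\subsection{Choice of parameters. \normalfont ---}\label{parameters}
We fix $m$ and a number $\sigma>0$, small enough in terms of $m$. Let $X$ be
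large and $L=\log X$. Let $S,Q,T,P$ be powers of two such that:
\begin{equation}\label{ranges}
X^\sigma\leq S\leq X^{2\sigma},\quad S\leq Q\leq S^2,\quad S^3\leq T\leq S^4,\quad
S^{2m+9}\leq P\leq S^{2m+10},
\end{equation}
and put:
$$
M=\frac XT,\qquad U=XT,\qquad Z=\frac U{PQ},\qquad K=TS^m,\qquad H=\frac{X^{1/m}}{8S}.
$$
Implied constants may depend on $m$ and $\sigma$, but an exponent written
$S^{O(1)}$ depends on $m$ only. For an integer $h\in(H,2H]$ we put $d=h^m$. Thus
$dK\asymp U=MT^2$ and $K^2\leq P/S$. Four sets are attached to $h$.

\pb $\cS$ is the set of primes $s\equiv3\pmod4$ in $(S,2S]$ which do not divide
$h$.

\pb $\cP$ contains one Gaussian prime $\kappa$ of norm $p$ for each prime
$p\equiv1\pmod4$ in $(P,2P]$ which does not divide $h$.

\pb $\cQ$ is the set of all $\lambda\in\ZZ[i]$ whose norm is a prime in $(Q,2Q]$
which does not divide $h$.

\pb $\cR$ is the set of primitive $z$ such that $Z/4\leq N(z)\leq2Z$ and $N(z)$
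is coprime to $h$ and to all the primes $\leq2P$.

\smallskip
We shall solve $[w,u]=y^m$ with $y=hs$, $u=\kappa\lambda z$ and
$M\leq N(w)\leq2M$.

Cut $[Z/4,2Z]$ into intervals $I$ of equal length $|I|\asymp Z\exp(-L^{1/3})$.
Let $\cZ$ be a set of primitive elements whose norms have no prime factor
$\leq2P$. We call $\cZ$ \emph{regular} if, for each $I$, it has $\gg|I|/L$
elements with norm in $I$. Fix such a set. For $N(z)\in I$, let $\theta(z)$ be
the proportion of the elements of $\cR$ with norm in $I$ that belong to $\cZ$. By
an upper bound sieve, $\cR$ has $O(|I|/L)$ elements with norm in $I$. Coprimality
to $h$ removes only $O(Z/P)$ elements of $\cZ$ of norm at most $2Z$. Hence $1\ll\theta\leq1$. We put:
$$
\beta=\mathbf 1_{\cZ\cap\cR}-\theta\mathbf 1_{\cR},\qquad
f(u)=\sum_{\substack{u=\kappa\lambda z\\ \kappa\in\cP,\ \lambda\in\cQ}}\beta(z).
$$
The function $f$ is real and bounded. It is supported on primitive $u$ with
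$U/4\leq N(u)\leq8U$, whose norms are coprime to $h$ and to all the primes $\leq Q$. Since
$\beta$ has sum zero over each $I$:
\begin{equation}\label{meanzero}
\sum_z\beta(z)|z|^{it}\ll(1+|t|)Z\exp(-L^{1/3}).
\end{equation}

\subsection{Matrices of given determinant. \normalfont ---}
We need the equidistribution of Hecke points in the following form.

\begin{lem}\label{hecke}
Let $b,q$ be coprime positive integers and let $R,\Delta\geq1$. Let
$\phi:M_2(\RR)\to[-1,1]$ be supported in the ball of radius $\sqrt{bR}$, with
Lipschitz constant $\Delta/\sqrt b$. Let $\vartheta$ be a function of mean zero,
bounded by $1$, on the matrices of determinant $b$ modulo $q$. Then:
$$
\sum_{\gamma\in M_2(\ZZ),\ \det\gamma=b}\phi(\gamma)\vartheta(\gamma)\ll q^3\Delta R^2b^{19/20}.
$$
\end{lem}

\begin{proof}
Let $\cM$ be the set of integer matrices of determinant $b$ in one class modulo
$q$. On $\Gamma(q)\backslash\SL_2(\RR)$, with a fixed Haar measure on
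$\SL_2(\RR)$, consider:
$$
F_1(g)=\sum_{\gamma\in\Gamma(q)}\phi(\sqrt b\,\gamma g),\qquad
F_2(g)=\sum_{\gamma\in\cM}\phi(\gamma g).
$$
We have $\|F_1\|_\infty\ll R^2$ and $\|F_1\|_1\ll R$, so $\|F_1\|_2\ll R^2$. The
function $F_2$ is the image under the $b$-th Hecke operator of a left translate of
$F_1$ by an element of $\SL_2(\ZZ)$. Hence
$\|F_2-c_0\|_2\ll R^2b^{3/4+o(1)}$, where the constant $c_0$ does not depend on the
class $\cM$.

By the divisor bound, there are $O((bR)^{1+o(1)})$ integer matrices of
determinant $b$ and norm $O(\sqrt{bR})$. So
$F_2(g)-F_2(1)\ll\eta\Delta R^2b^{1+o(1)}$ when $g$ is within $\eta$ of the
identity. Average over this neighborhood, whose volume is $\asymp\eta^3$, taking for
$\eta$ a small multiple of $b^{-1/10}$. This gives
$F_2(1)=c_0+O(\Delta R^2b^{9/10+o(1)})$. It remains to multiply by $\vartheta$ and
to sum over the at most $q^3$ classes.
\end{proof}

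\subsection{Random submatrices. \normalfont ---}
The next lemma is a block version of a known bound for random principal
submatrices (see~\cite{Tropp}), with the same scheme of proof.

\begin{lem}\label{random}
Let $\cA$ be a square matrix of size $n\geq3$ whose index set is partitioned into
blocks. Let the $D_j$ be independent random diagonal projections, $D_j$ being
supported in the $j$-th block, with $\|\EE D_j\|\leq\delta$. Put $D=\sum D_j$.
Suppose that we always have:
$$
D_j\cA D_j=0,\qquad \|D_j\cA\|,\ \|\cA D_j\|\leq\alpha_1,\qquad\|D_j\cA D_{j'}\|\leq\alpha_2.
$$
Then, for $1\leq\ell\leq\log n$:
$$
(\EE\|D\cA D\|^{2\ell})^{1/2\ell}\ll\delta\|\cA\|+\alpha_1\sqrt{\delta\log n}+\alpha_2\log n.
$$
\end{lem}

\begin{proof}
We may take $\ell=\log n$. Write $\|\cdot\|_*=(\EE\|\cdot\|^{2\ell})^{1/2\ell}$.
Distribute the blocks at random into two classes, which gives $D=D'+D''$. As the
diagonal blocks vanish, $D\cA D$ is four times the average of $D'\cA D''$. So it
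is enough to bound $\|D'\cA D''\|_*$ for a fixed distribution.

Let $\cB$ be a matrix independent of $D'$. We apply~(\ref{rosenthal}) to
$Y_j=\cB^*D_j\cB$, conditionally on $\cB$. Taking the maximum outside the
expectation costs a factor $n^{1/2\ell}\ll1$. Thus:
$$
\|D'\cB\|_*\ll\sqrt\delta\,\|\cB\|_*+\sqrt\ell\,\max_j\|D_j\cB\|_*,
$$
where $j$ runs over the first class. Take $\cB=\cA D''$. The same inequality,
applied to $D''$ and to the adjoint matrices, gives
$\|\cA D''\|_*\ll\sqrt\delta\|\cA\|+\sqrt\ell\alpha_1$ and
$\|D_j\cA D''\|_*\ll\sqrt\delta\alpha_1+\sqrt\ell\alpha_2$.
\end{proof}

\section{Study of the bilinear form}

In this section we bound, on average over $h$, the sum:
$$
V_h=\sum_{\substack{w\text{ primitive}\\ M\leq N(w)\leq2M}}
\Big|\sum_{s\in\cS}\ \sum_{[w,u]=ds^m}f(u)\Big|^2 .
$$
The trivial bound is $O(US^2)$.

\subsection{Reduction to a congruence. \normalfont ---}\label{reduction}
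By a \emph{lattice} we mean a subgroup $\Lambda=\ZZ e+d\ZZ[i]$ with $e$
primitive. It has index $d$. Lattices correspond to the points of the projective
line modulo $d$, so there are $O(dL)$ of them. A primitive $u$ lies in exactly one
lattice, which consists of the $w$ such that $d\mid[w,u]$.

Let $\Psi\geq0$ be a smooth radial function with compact support in $\CC^*$, at
least $1$ where $1\leq N\leq2$. By positivity:
\begin{equation}\label{majorant}
V_h\leq\sum_\Lambda\sum_{w\in\ZZ[i]}\Psi\Big(\frac w{\sqrt M}\Big)
\Big|\sum_{s\in\cS,\ s\nmid w}\ \sum_{u\in\Lambda,\ [w,u]=ds^m}f(u)\Big|^2 .
\end{equation}
We expand the square, with variables $(s,u)$ and $(s',u')$, and we put
$k=[u,u']/d$. This is an integer of size $O(K)$.

For a given $s$ there are $O(MTL)$ pairs $(w,u)$. Indeed the content $g$ of $w$
divides $ds^m$, and it leaves $O(M/g^2)$ choices for $w$ and then $O(gT)$ for $u$.
The vector $w$ lies in $\Lambda$. It is primitive in $\Lambda$, because its content
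there divides $s^m$ and $s\nmid w$. So, once $s'$ is chosen, $u'$ runs over $O(T)$
terms of a progression of step $w$, along which $k$ moves by steps of $s^m$.

Let $B$ be a large constant. By this count, the terms with $s=s'$ and the terms
with $|k|\leq2KL^{-B}$ contribute $O(US^2L^{1-B})$ in absolute value. We may thus
assume $s\neq s'$ and insert a factor $\Omega(kL^B/K)$, where $\Omega$ is smooth,
vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$.

The linear relation between three vectors of the plane reads:
\begin{equation}\label{relation}
kw=s'^mu-s^mu'.
\end{equation}
Since $u$ and $u'$ are primitive, it implies that $(k,ss')=1$ and that
$a(u,u')(s/s')^m\equiv1\pmod k$. Conversely, under these two conditions,
(\ref{relation}) defines $w\in\ZZ[i]$ with $[w,u]=ds^m$ and $[w,u']=ds'^m$, and
then neither $s$ nor $s'$ divides $w$. Let $\delta_k$ be the indicator function of
$1$ in $(\ZZ/k\ZZ)^*$. The right-hand side of~(\ref{majorant}) is therefore:
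\begin{equation}\label{expanded}
\sum_{s\neq s'}\ \sum_{\substack{u,u':\ [u,u']=dk\\ (k,ss')=1}}
f(u)f(u')W(u,u')\,\delta_k\big(a(u,u')(s/s')^m\big)+O(US^2L^{1-B}).
\end{equation}
Here $W$ is the product of $\Omega(kL^B/K)\Psi((s'^mu-s^mu')/k\sqrt M)$ and of
fixed smooth cutoffs in $N(u)/U$ and $N(u')/U$, equal to $1$ on the support of $f$.

The weight $W$ is a smooth function of $\log|u|$, $\log|u'|$ and $\arg(u'/u)$. Its
support has bounded size and its derivatives of order $j$ are $O(L^{Bj})$. Hence
each of the functions $W$ and $WK/|k|$ has an expansion:
\begin{equation}\label{fourier}
\sum_{n\in\ZZ}\iint\widehat W(n,t,t')\psi_{n,t}(u)\overline{\psi_{n,t'}(u')}\,dt\,dt',
\qquad
\widehat W\ll\frac{L^{7B}}{(1+n^2)(1+t^2)(1+t'^2)},
\end{equation}
uniformly in $h,s,s'$.

Finally we put $F=S^{1/10}$ and write
$\delta_k=\varphi(|k|)^{-1}\sum_{\chi\bmod k}\chi=\delta_k^\sharp+\delta_k^\flat$.
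The first part collects the characters of conductor at most $F$, and the second part the others. This
splits the sum in~(\ref{expanded}) as $V_h^\sharp+V_h^\flat$.

\subsection{Exchange of two primes. \normalfont ---}
We begin with $V_h^\flat$. On the support of $W$ we have $|k|\geq S^3$. We keep
this condition, apply~(\ref{fourier}) and fix $n,t,t'$. We are left with sums:
$$
\Sigma=\sum_{[u,u']=dk}f(u)\psi_{n,t}(u)\,\overline{f(u')\psi_{n,t'}(u')}\,E_k(a(u,u')),
$$
where $E_k=0$ if $|k|<S^3$, and otherwise, for some coefficients
$|\eta(s,s')|\leq1$:
$$
E_k(a)=\sum_{s\neq s',\ (k,ss')=1}\eta(s,s')\,\delta_k^\flat\big(a(s/s')^m\big).
$$
A unit modulo $k$ has at most $S^{o(1)}$ roots of order $m$. Each root is
congruent to at most one fraction $s/s'$, because $|k|>4S^2$. So the same sum with
$\delta_k$ in place of $\delta_k^\flat$ is bounded by $S^{o(1)}$ and supported on
at most $S^2$ classes. The function $E_k$ is an orthogonal projection of this sum,
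and differs from it by $O(S^2F^2/\varphi(|k|))=O(1)$. Hence:
\begin{equation}\label{kernel}
|E_k(a)|\leq S^{o(1)},\qquad\sum_{a}|E_k(a)|^2\leq S^{2+o(1)}.
\end{equation}

Let $\beta_1(z)=\sum_{\lambda\in\cQ,\,\lambda|z}\beta(z/\lambda)$. We write
$u=\kappa'z$ and $u'=\kappa z'$, with $\kappa,\kappa'\in\cP$ of norms $p,p'$, and
we put:
$$
v=\bar\kappa z,\qquad v'=\bar\kappa'z'.
$$
These elements are primitive, of norm $\asymp U$, and $\bar vv'=\bar uu'$. In
particular $[v,v']=dk$. The primes $p,p'$ exceed $|k|$. Multiplying the congruence
$u'\equiv a(u,u')u$ by $\bar\kappa\bar\kappa'$, we find
$a(u,u')=a(v,v')p/p'$. Therefore:
\begin{equation}\label{exchanged}
\Sigma=\sum_{\substack{(v,\kappa),(v',\kappa')\\ [v,v']=dk}}
\xi(v,\kappa)\overline{\xi'(v',\kappa')}\,E_k\big(a(v,v')p/p'\big),
\end{equation}
where $\xi(v,\kappa)=\beta_1(z)\psi_{n,t}(z)\overline{\psi_{n,t'}(\kappa)}$ and
$\xi'(v',\kappa')=\beta_1(z')\psi_{n,t'}(z')\overline{\psi_{n,t}(\kappa')}$. From
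now on we only use that $\xi$ and $\xi'$ are bounded, and supported on the pairs
$(v,\kappa)$ with $v$ primitive, $N(v)\asymp U$ and $\bar\kappa\mid v$. Each $v$
occurs in $O(1)$ such pairs.

\subsection{The large conductors. \normalfont ---}
In each term of~(\ref{exchanged}), $v$ and $v'$ lie in the same lattice $\Lambda$.
Choose a reduced basis $(e_1,e_2)$ of $\Lambda$, and view it as an integer matrix
$\gamma$ of determinant $d$. There is a power of two $J\geq1$ with
$N(e_1)\asymp d/J^2$ and $N(e_2)\asymp dJ^2$. If $\Lambda$ contributes, it contains
two independent vectors of norm $O(U)$, so $J^2\ll K$.

Write $v=\gamma\bx$ and $v'=\gamma\bx'$. Then $k=\det(\bx,\bx')$ and
$a(v,v')=a(\bx,\bx')$ modulo $k$. For a suitable constant $C$, the vectors $\bx$
and $\bx'$ belong to:
$$
\cX_J=\left\{\bx\in\ZZ^2\text{ primitive}:\ K/C\leq x_1^2/J^2+J^2x_2^2\leq CK\right\}.
$$
This set has $O(K)$ elements, and the determinant of two of them is $O(K)$. Given
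$\bx$ and $k$, it contains $O(1)$ vectors $\bx'$ with $\det(\bx,\bx')=k$.

Let $\cA$ be the matrix indexed by $\cX_J\times\cP$ with entries
$E_k(a(\bx,\bx')p/p')$. It depends on $\Lambda$ only through $J$. For any integer
matrix $\gamma$ of determinant $d$, the condition $\bar\kappa\mid\gamma\bx$ defines
a line modulo $p$. Let $D_\kappa$ be the projection on the indices $(\bx,\kappa)$
with $\bx$ on this line, and let $D=D(\gamma)=\sum_\kappa D_\kappa$. The
contribution of $\Lambda$ to~(\ref{exchanged}) is then $O(K\|D\cA D\|)$.
By~(\ref{kernel}), it is also $O(K^2S^{o(1)})$.

We now estimate the three quantities of Lemma~\ref{random}, for arbitrary
positions of the lines.

\pb {\sl The whole matrix.} For a vector $\zeta$ on $\cX_J\times\cP$ put
$\widehat\zeta(\bx,\chi)=\sum_\kappa\zeta(\bx,\kappa)\chi(p)$. Expanding
$\delta_k^\flat$, we see that the form defined by $\cA$ on two vectors
$\zeta,\zeta'$ is bounded by:
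$$
S^2\sum_{F<c\ll K}\ \sideset{}{^*}\sum_{\chi\bmod c}\ \sum_{\bx,\bx':\ c\mid k\neq0}
\frac{|\widehat\zeta(\bx,\chi)|^2+|\widehat{\zeta'}(\bx',\chi)|^2}{\varphi(|k|)}.
$$
For fixed $\bx$ and $c$, the sum of $1/\varphi(|k|)$ over $\bx'$ is
$O(L/\varphi(c))=O(L^2/F)$, and the same holds with $\bx$ and $\bx'$ exchanged.
As $K^2\leq P$, the large sieve gives $\|\cA\|\ll PS^2L^2/F$.

\pb {\sl The blocks.} Two vectors of $\cX_J$ on the same line modulo $p$ have a
determinant which is divisible by $p$ and smaller than $p$ in absolute value. So they are equal or
opposite. Hence $D_\kappa$ has rank at most $2$ and $D_\kappa\cA D_\kappa=0$.
By~(\ref{kernel}), $\|D_\kappa\cA D_{\kappa'}\|\leq S^{o(1)}$.

\pb {\sl The rows and columns.} Each class modulo $k$ contains $O(P/|k|)$ primes
$p'$. By~(\ref{kernel}), the squared length of a row or column of $\cA$ is
$\ll\sum_{0<k\ll K}S^{2+o(1)}P/k$. So $\|D_\kappa\cA\|$ and $\|\cA D_\kappa\|$ are
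at most $\sqrt P\,S^{1+o(1)}$.

\smallskip
Suppose first that the lines are independent and uniformly distributed. Then
$\|\EE D_\kappa\|=1/(p+1)$. Take $\ell=60m+270$. Lemma~\ref{random} gives
$(\EE\|D\cA D\|^{2\ell})^{1/2\ell}\leq S^{19/10+o(1)}$. As $\cA$ has size $O(KP)$:
\begin{equation}\label{trace}
\EE\tr(D\cA D\cA^*)^\ell\leq KP\,S^{2\ell\cdot19/10+o(1)}.
\end{equation}
This trace is the sum of the $2\ell$-th powers of the singular values of
$D\cA D$.

We return to the lines defined by $\gamma$. Expanding each $D$, the trace is a sum
of at most $P^{2\ell}$ terms. Each term is bounded by $S^{O(1)}$, and depends only
on $\gamma$ modulo a product $q$ of at most $2\ell$ distinct primes $p$. These
primes do not divide $d$. If $\gamma$ is uniform among the matrices of determinant
$d$ modulo $q$, the corresponding lines are independent and uniform.

Let $\phi$ be a smooth majorant of a ball of radius $O(\sqrt{dK})$ which contains
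all our reduced bases. Lemma~\ref{hecke}, applied to each term, gives:
$$
\sum_{\det\gamma=d}\phi(\gamma)\tr(D\cA D\cA^*)^\ell
=\Big(\sum_{\det\gamma=d}\phi(\gamma)\Big)\EE\tr(D\cA D\cA^*)^\ell+O(S^{O(1)}d^{19/20}).
$$
The sum of the $\phi(\gamma)$ is at most $dKS^{o(1)}$. By~(\ref{trace}), the number
of lattices for which $\|D\cA D\|>S^{39/20}$ is therefore:
$$
\ll dK^2P\,S^{-\ell/10+o(1)}+S^{O(1)}d^{19/20}\ll d/K^2,
$$
because $K^4P\leq S^{6m+26}$ and $\sigma$ is small. There are $O(L)$ values of $J$,
so these lattices contribute $O(dS^{o(1)})$ to~(\ref{exchanged}). The other lattices
contribute $O(dL\cdot KS^{39/20})$. After integrating in~(\ref{fourier}), we have
proved:

\begin{fact}\label{flat}
For every $h$ we have $V_h^\flat\ll US^{2-1/30}$.
\end{fact}

\subsection{The small conductors. \normalfont ---}
We turn to $V_h^\sharp$ and fix $s\neq s'$. We have:
$$
\delta_k^\sharp=\frac1{|k|}\sum_{e\mid k}\frac{\mu^2(e)}{\varphi(e)}
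\sum_{c\mid k,\ c\leq F}\ \sideset{}{^*}\sum_{\chi_0\bmod c}\chi_0 .
$$
There are $O(U)$ pairs $(u,u')$ for each $k$, and at most $F^2$ characters
$\chi_0$. So we may drop the condition $(k,ss')=1$ and restrict to $e\leq F^3$,
with an error $O(UL/F)$. We then expand $WK/|k|$ by~(\ref{fourier}). This function
vanishes near $k=0$, so the pairs with $k=0$ may be included.

Fix $e$ and $c$, and let $q\leq F^4$ be their least common multiple. The sum of
$\mu^2(e)/\varphi(e)$ over the pairs $(e,c)$ with a given $q$ is at most
$\prod_{p|q}(1+2/(p-1))\ll L$. The elements of the support of $f$ are units
modulo $dq$. Put:
$$
G=(\ZZ[i]/dq\ZZ[i])^*,\qquad G_0=(\ZZ/dq\ZZ)^*,\qquad\text{so that}\quad
dq/L\ll[G:G_0]\ll dqL.
$$
The condition $dq\mid[u,u']$ means that $u'/u\in G_0$, and then $a(u,u')=u'/u$.
The character $\chi_0$ of $G_0$, extended by zero to $G$, is the average of the
$[G:G_0]$ characters of $G$ which extend it. All these characters belong to the group
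$\cG_q$ of characters of $G$ which are trivial on
$\{a\in G_0:a\equiv1\bmod q\}$, and distinct $\chi_0$ have distinct extensions.
Since $dK\asymp U$, we obtain:
\begin{equation}\label{sharp}
V_h^\sharp\ll\frac{S^2L^{7B+2}}U\sum_n\int\sum_{q\leq F^4}\frac{\Theta_h(q,n,t)}q\,
\frac{dt}{(1+n^2)(1+t^2)}+\frac{US^2L}F,
\end{equation}
where:
$$
\Theta_h(q,n,t)=\sum_{\chi\in\cG_q}\Big|\sum_uf(u)\chi(u)\psi_{n,t}(u)\Big|^2 .
$$

\begin{lem}\label{meanvalue}
Let $Y\geq dq^2$, and let the $a_z$ be bounded and supported on primitive elements
of norm at most $Y$. Then
$\sum_{\chi\in\cG_q}|\sum_za_z\chi(z)|^2\ll L^2Y^2$.
\end{lem}

\begin{proof}
We have $\#\cG_q\ll dq^2L$. By orthogonality, it is enough to show that there are
$O(LY^2/dq^2)$ pairs $z,z'$ with $z'\equiv az\pmod{dq}$ for some integer
$a\equiv1\pmod q$. Such a pair lies in one lattice $\Lambda$, and
$z'-z\in q\Lambda$. If $e_1$ is a shortest vector of $\Lambda$, the number of pairs in $\Lambda$ is:
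$$
\ll\frac Yd\Big(1+\frac{\sqrt Y}{q|e_1|}+\frac Y{dq^2}\Big).
$$
The content $g$ of $e_1$ divides $d$, and a vector of content $g$ lies in at most
$g\prod_{p|g}(1+1/p)$ lattices. So there are $O(\rho^2L)$ lattices with $|e_1|\leq\rho$.
As $|e_1|\ll\sqrt d$, it follows that $\sum_\Lambda|e_1|^{-1}\ll L\sqrt d$.
Summing over $\Lambda$ gives the required count.
\end{proof}

In particular $\Theta_h(q,n,t)\ll L^2U^2$. So, for $B_1$ large, the part
of~(\ref{sharp}) where $|n|$ or $|t|$ exceeds $L^{B_1}$ saves any prescribed power
of $L$ over $US^2$. Fix $n$ and $t$ below this bound. We use the prime $\lambda$ as
a short factor, in the manner of~\cite{MR}.

Call a primitive residue character $\chi$ of $\ZZ[i]$, with conductor of norm at
most $X^2$, \emph{exceptional} if the sum of $\chi\psi_{n,t}$ over all the elements
of prime norm in $(Q,2Q]$ exceeds $QL^{-B_2}$ in absolute value. This notion does
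not depend on $h$, and this sum differs from the sum over $\cQ$ by $O(1)$. Let
$j=\lceil4/\sigma\rceil$, so that $Q^j\geq X^4$. The $j$-th power of the sum has
bounded coefficients, supported on norms $O(Q^j)$. By the large sieve in $\ZZ[i]$,
there are $O(L^{2jB_2})$ exceptional characters. Let $B_3$ be any constant. By the
Siegel--Walfisz theorem, for large $X$, an exceptional character either has a
conductor of norm greater than $L^{B_3}$, or is trivial, in which case $n=0$.
Since $dq\leq X$, the characters of $\cG_q$ fall into three cases.

\pb {\sl Characters not induced by an exceptional one.} We factor out the sum over
$\lambda$ and apply Lemma~\ref{meanvalue} to the sum over $\kappa z$. This is
allowed because $U/Q\gg dS^2\geq dq^2$. The contribution to $\Theta_h$ is
$O(U^2L^{2-2B_2})$.

\pb {\sl The trivial character, when $n=0$.} By~(\ref{meanzero}), it contributes
$O(U^2\exp(-L^{1/3}))$.

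\pb {\sl Characters induced by a nontrivial exceptional $\chi$.} Let $c_\chi$ be
the least positive integer in the conductor of $\chi$, so that
$c_\chi>L^{B_3/2}$. The contribution of $\chi$ is $O(U^2)$, and it occurs only if
$c_\chi\mid h^mq$. In that case $(c_\chi,q)\geq c_\chi^{1/2}$ or
$(c_\chi,h)\geq c_\chi^{1/2m}$. Summing over the possible common divisors, and
writing $\tau$ for the divisor function:
$$
\sum_{H<h\leq2H}\ \sum_{q\leq F^4,\ c_\chi\mid h^mq}\frac1q\ll
HL\,\tau(c_\chi)c_\chi^{-1/2m}\ll HL^{1-B_3/5m}.
$$

\smallskip
Altogether:
$$
\sum_h\sum_{q\leq F^4}\frac{\Theta_h(q,n,t)}q\ll HU^2\big(L^{3-2B_2}+L^{1+2jB_2-B_3/5m}\big).
$$
We choose $B$, $B_1$, $B_2$, $B_3$ large, in this order, and combine
(\ref{expanded}), Fact~\ref{flat} and~(\ref{sharp}). This proves the bilinear
estimate:

\begin{prop}\label{bilinear}
For every $A>0$ we have $\sum_{H<h\leq2H}V_h\ll_AHUS^2L^{-A}$.
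\end{prop}

\section{The main term}

Fix $h$ and $s\in\cS$, and put $y=hs$. Let $\cW_h$ be any set of primitive $w$ with
$M\leq N(w)\leq2M$ and $(N(w),h)=1$. As $s\equiv3\pmod4$, we also have
$(N(w),y)=1$. In this section we bound from below the number of solutions of
$[w,\kappa\lambda z]=y^m$ with $w\in\cW_h$, $\kappa\in\cP$, $\lambda\in\cQ$ and $z\in\cR$.

\subsection{Sifting along a line. \normalfont ---}
Let $\Phi(u)=\Phi_0(N(u)/U)$, where $\Phi_0$ is a fixed nonzero smooth function
with values in $[0,1]$ and support in $[1,2]$. For $w\in\cW_h$, the solutions of
$[w,u]=y^m$ form a progression $u_0+jw$. It lies on a line at distance
$y^m/|w|\leq\sqrt U/2$ from the origin, so that
$I_w=\int\Phi(u_0+tw)\,dt\asymp T$.

By~(\ref{norm}), a prime $p\mid y$ divides $N(u)$ if and only if it divides $u$,
and this happens for exactly one class of $j$ modulo $p$. A rational prime
$p\nmid y$ never divides $u$. Suppose that $\Phi(u)\neq0$, that
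$u=\kappa\lambda z$, and that $N(z)$ has no prime factor $\leq2P$. Then $z\in\cR$,
unless $u$ is divisible by a prime factor $p>2P$ of $h$. Since $T<P$, this
exception concerns $O(1)$ values of $u$ for each $w$.

We sift $N(u/\kappa\lambda)$ with the weights $\nu_e$ of the fundamental lemma,
for $Y=2P$. Write $e=ge_1$ with $g\mid y$ and $(e_1,y)=1$. Then $e$ divides
$N(u/\kappa\lambda)$ if and only if $g\mid u$ and an ideal $\fe_1$ of norm $e_1$
divides $u/\kappa\lambda$. This ideal is then unique, and
$\fe=\kappa\lambda\fe_1$ is primitive. So the number of solutions for a given $w$
is at least:
\begin{equation}\label{sifted}
\sum_{g\mid y}\ \sum_{[w,u]=y^m,\ g\mid u}\Phi(u)\sum_{\fe\mid u}a_g(\fe)-O(1),
\end{equation}
where $g$ is squarefree and $a_g(\fe)$ is the sum of the $\nu_{gN(\fe_1)}$ over the decompositions
$\fe=\kappa\lambda\fe_1$. These coefficients are bounded. They are supported on
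primitive ideals whose norm is coprime to $y$ and at most $S^{O(1)}$. We put:
$$
\cE_g(w,u)=\sum_\fe a_g(\fe)\Big(\mathbf 1_{\fe\mid u}-\frac{\mathbf 1_{(\fe,w)=1}}{N(\fe)}\Big).
$$
The sum of $\Phi(u)$ over the $u$ of the line which are divisible by $g$ is $I_w/g+O(1)$. So,
leaving aside the terms in $\cE_g$, the expression~(\ref{sifted}) equals:
$$
I_w\sum_{\kappa,\lambda\,\nmid\, w}\frac1{N(\kappa\lambda)}\sum_e\nu_e\varrho(e)+O(X^{o(1)}).
$$
Here $\varrho$ is multiplicative and depends on $y,w,\kappa,\lambda$. If $p\mid y$ then
$\varrho(p)=1/p$. Otherwise $p\varrho(p)$ is the number of ideals $\mathfrak p$ of
norm $p$ such that $\mathfrak p\nmid w$ and $\kappa\lambda\mathfrak p$ is
primitive. Hence $\prod_{p\leq2P}(1-\varrho(p))\gg\varphi(h)/hL$. By the
fundamental lemma, the displayed quantity is $\gg TL^{-3}\varphi(h)/h$.

\subsection{The remainder. \normalfont ---}
Since $\fe$ is coprime to $g$, we have $\cE_g(w,gu)=\cE_g(w,u)$. Put $b=y^m/g$. We
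show that, for each $g$:
\begin{equation}\label{remainder}
\sum_{w\in\cW_h}\Big|\sum_{[w,u]=b}\Phi(gu)\cE_g(w,u)\Big|^2\ll MTX^{o(1)}.
\end{equation}
If $g>T$, the inner sum has $O(1)$ terms, each at most $X^{o(1)}$. So we assume
$g\leq T$. We majorize the left-hand side by a sum over all $w$, with weight
$\Psi(w/\sqrt M)$, and over the classes of solutions $u$ modulo $\ZZ w$. As in
section~\ref{reduction}, there are $O(ML)$ pairs made of a vector $w$ and a class.
After expanding the square, this majorant is:
\begin{equation}\label{correlation}
\sum_{j\ll T}\ \sum_{[w,u]=b}\Psi\Big(\frac w{\sqrt M}\Big)\Phi(gu)\Phi(gu+gjw)\,
\cE_g(w,u)\cE_g(w,u+jw).
\end{equation}
Let $C(j)$ be the mean of $\cE_g(w,u)\cE_g(w,u+jw)$ over the matrices $(w,u)$ of
determinant $b$ modulo the least common multiple of the $N(\fe)$. We apply
Lemma~\ref{hecke} for each $j$ and each pair of ideals, with $q$, $R$ and $\Delta$
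all at most $S^{O(1)}$. This replaces the product of the two $\cE_g$
in~(\ref{correlation}) by $C(j)$, with a total error
$O(S^{O(1)}X^{19/20})=O(MT)$.

For each $\fe$, the corresponding term of $\cE_g(w,u+jw)$ has period $N(\fe)$ in
$j$ and mean zero. Indeed, if $(\fe,w)=1$, then $u+jw$ runs once through the cyclic
group $\ZZ[i]/\fe$ during a period. If $(\fe,w)\neq1$, then $\fe$ never divides $u+jw$, because
$N(\fe)$ is coprime to $b$. So the Fourier coefficient of
$j\mapsto\cE_g(w,u+jw)$ at $\alpha\in\QQ/\ZZ$ vanishes for $\alpha=0$. If
$\alpha$ has denominator $q$, it is
$\ll\sum_{q\mid N(\fe)}|a_g(\fe)|/N(\fe)\ll X^{o(1)}/q$. The mean defining $C(j)$ is
invariant under $u\mapsto u+w$, whence:
$$
C(j)=\sum_{\alpha\neq0}\widehat C(\alpha)e^{2\pi ij\alpha},\qquad
0\leq\widehat C(\alpha)\ll X^{o(1)}q^{-2},\qquad q\leq S^{O(1)}.
$$
We insert this in~(\ref{correlation}) and form the square again. By partial
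summation, $\sum_j\Phi(gu+gjw)e^{2\pi ij\alpha}\ll\min(T,\|\alpha\|^{-1})$, where
$\|\alpha\|$ is the distance to the nearest integer. The
sum of the squares of these bounds over the $\alpha$ of denominator $q$ is $O(qT)$.
So the main part of~(\ref{correlation}) is $\ll ML\sum_qX^{o(1)}T/q$, which
proves~(\ref{remainder}).

There are at most $X^{o(1)}$ values of $g$. By Cauchy's inequality, we conclude:

\begin{fact}\label{model}
The number of $(w,\kappa,\lambda,z)\in\cW_h\times\cP\times\cQ\times\cR$ with
$[w,\kappa\lambda z]=(hs)^m$ is at least
$c_1TL^{-3}\frac{\varphi(h)}h\#\cW_h-O(MT^{2/3})$, for a constant $c_1>0$.
\end{fact}

\section{Existence of friable values}

\subsection{Values with prescribed factors. \normalfont ---}
Recall that $\mathbf 1_{\cZ\cap\cR}=\theta\mathbf 1_\cR+\beta$ and $\theta\gg1$.
For the first term, we sum Fact~\ref{model} over $h$ and over the $\gg S/L$ primes
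$s$. For the second, Cauchy's inequality and Proposition~\ref{bilinear} with
$A=20$ give the bound $O(HMTSL^{-10})$. Hence the number of solutions
$(h,s,w,\kappa,\lambda,z)$ of $[w,\kappa\lambda z]=(hs)^m$ with $w\in\cW_h$ and
$z\in\cZ\cap\cR$ is at least:
\begin{equation}\label{count}
c_2\frac{TS}{L^4}\sum_{H<h\leq2H}\frac{\varphi(h)}h\#\cW_h-O(HMTSL^{-10}),
\qquad c_2>0.
\end{equation}
Note that $HMTS\asymp X^{1+1/m}$. By~(\ref{norm}), each solution gives a pair
$(x,y)$ with $|x|\leq4X$ and $1\leq y\leq X^{1/m}$.

We now let $(S,Q,T,P)$ run over the $\gg L^4$ choices allowed by~(\ref{ranges}).
A given pair $(x,y)$ arises $O(1)$ times in all. Indeed $s$ is a prime factor of $y$
greater than $X^\sigma$, and $\kappa,\lambda,z$ are products of prime factors of
$x+iy^m$ of norm greater than $X^\sigma$. These data determine $h$ and $w$, and they
leave $O(1)$ choices for the four parameters. So~(\ref{count}) yields:

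\begin{prop}\label{general}
Let $\omega\geq1/L$. Suppose that for each choice of parameters we are given a
regular set $\cZ$ and sets $\cW_h$ with
$\sum_h\frac{\varphi(h)}h\#\cW_h\gg\omega HM$, the implied constants being
uniform. Then there are $\gg\omega X^{1+1/m}$ pairs $(x,y)$ with $|x|\leq4X$ and
$1\leq y\leq X^{1/m}$ such that, for some choice of parameters and some $h$:
$$
x^2+y^{2m}=N(w)N(\kappa)N(\lambda)N(z),\qquad
w\in\cW_h,\ \kappa\in\cP,\ \lambda\in\cQ,\ z\in\cZ.
$$
\end{prop}

\subsection{Friable values and almost prime values. \normalfont ---}
It remains to choose the sets. Prime factors are counted with multiplicity.

\begin{theo}
Let $m\geq1$, let $X$ be large, and consider the pairs of integers $1\leq x\leq X$,
$1\leq y\leq X^{1/m}$.
\begin{enumerate}
\item Let $\varepsilon>0$. Then $P^+(x^2+y^{2m})\leq X^\varepsilon$ for
$\gg_{m,\varepsilon}X^{1+1/m}$ pairs. This remains true if the parity of the number
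of prime factors of $x^2+y^{2m}$ is prescribed.
\item Let $r\geq4$. Then $x^2+y^{2m}$ has exactly $r$ prime factors for
$\gg_{m,r}X^{1+1/m}/\log X$ pairs.
\end{enumerate}
\end{theo}

\begin{proof}
We may replace $X$ by $X/4$ and $x$ by $|x|$, and the pairs with $x=0$ are
negligible. So it is enough to apply Proposition~\ref{general}.

For the first statement, fix $j\geq4$ with $2/j\leq\varepsilon$. Take $\sigma$ so small
that $2P<X^{1/2j}$ and $M,Z\geq X^{9/10}$. Call an element a \emph{$j$-product} if
its norm is a product of $j$ distinct primes of $[X^{1/2j},X^{2/j}]$. Let $\cZ$ be
the set of $j$-products. It is regular, by the prime number theorem modulo $4$ with
its classical error term.

Let $\cW$ be the set of $w=w_0w_1$ with $M\leq N(w)\leq2M$, where $w_0$ is
primitive of norm at most $X^{1/4j}$, and $w_1$ is a product of $j$ or $j+1$
Gaussian primes whose norms are distinct primes of $[X^{1/2j},X^{2/j}]$. We choose
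between $j$ and $j+1$, according to $w_0$, so as to obtain the prescribed parity.
These $w$ are primitive, and:
$$
\#\cW\gg\sum_{w_0}\frac M{N(w_0)L}\gg M.
$$
Let $\cW_h$ be the set of $w\in\cW$ with $(N(w),h)=1$, and let $p_0$ be a large
constant. There are $\gg HM/\log p_0$ pairs $(h,w)$ with $w\in\cW$ and $h$ free of
prime factors $\leq p_0$. For $O(HM/p_0)$ of them, $h$ and $N(w)$ have a common
prime factor. For $O(HM/p_0)$ of them, $\sum_{p\mid h}1/p\geq1/2$. All the others
satisfy $w\in\cW_h$ and $\varphi(h)/h\geq1/2$. If $p_0$ is large enough,
Proposition~\ref{general} therefore applies with $\omega=1$. All the prime factors of the values it produces are at most
$X^{2/j}$.

For the second statement, let $\cZ$ be the set of elements whose norm is a prime
greater than $2P$. Let $\cW_h$ be the set of $w$ with $M\leq N(w)\leq2M$ whose norm
is a product of $r-3$ distinct primes, all greater than $X^{1/r}$ and none dividing
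$h$. For $\sigma$ small in terms of $m$ and $r$ we have $\#\cW_h\gg M/L$. Since
$\sum_h\varphi(h)/h\gg H$, Proposition~\ref{general} applies with $\omega=1/L$.
\end{proof}

\end{document}
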